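\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Oldtheorem}{Theorem}
\renewcommand{\theOldtheorem}{\Alph{Oldtheorem}}
\newtheorem{Theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\JJ}{\mathbb{J}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hL}{\widehat{\Lambda}}
\newcommand{\bs}{\boldsymbol{\sigma}}
\DeclareMathOperator{\Sel}{Sel}
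\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}

\title{On factoring $p$-adic $L$-functions of even orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gross and Dasgupta each factored a $p$-adic $L$-function along a locus that carries no critical values. We regard their formulas as the cases $n=1$ and $n=2$ of a statement about $\SO(2n)$, and we prove that statement for every $n\ge2$. Let $W$ be the standard Galois representation of a Hida family of Siegel cusp forms of genus $n-1$, and let $\xi$ be a quadratic or trivial character of parity $(-1)^n$. Then $W\oplus\xi$ deforms to an $n$-parameter ordinary family $V$ of orthogonal representations. We show that the $p$-adic $L$-function of $V$ restricts to the product of that of $W$ and a Kubota--Leopoldt function, up to a factor independent of the cyclotomic variable. We impose residual and local conditions, and a torsion hypothesis on critical Selmer groups. We verify the last for families with large image and for families through symmetric powers. The proof uses two Hida families that cross at a limit of discrete series, and an induction with Taylor--Wiles primes.
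\end{abstract}

\maketitle
\tableofcontents

\section*{Motivation: Results of Gross and Dasgupta}

Suppose that a family of Galois representations decomposes along some locus. If critical values are dense in that locus, its $p$-adic $L$-function factors there by interpolation. The following two theorems are the basic examples in which there is nothing to interpolate.

\begin{Oldtheorem}[Gross \cite{Gr}]\label{gross}
Let $K$ be an imaginary quadratic field in which $p$ splits. On characters coming from $\Q$, the Katz $p$-adic $L$-function of $K$ is a product of two Kubota--Leopoldt functions.
\end{Oldtheorem}

\begin{Oldtheorem}[Dasgupta \cite{Da}]\label{dasgupta}
Let $F$ be a Hida family of elliptic modular forms. When its two weights are set equal, the Rankin--Selberg $p$-adic $L$-function of $F\times F^\vee$ is the product of the adjoint $p$-adic $L$-function of $F$ and a Kubota--Leopoldt function.
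\end{Oldtheorem}

Palvannan \cite{Pa} proved the counterpart of Theorem \ref{dasgupta} for Selmer groups, as Greenberg had done for Theorem \ref{gross}. He suggested in a footnote that these results should belong to a general framework. This paper proposes one and proves the analytic factorization in it.

The representations $\Ind_K^\Q\psi$, with $\psi$ anticyclotomic, and $\rho_F\otimes\rho_F^\vee$, suitably twisted, are orthogonal of dimensions $2$ and $4$. An ordinary orthogonal family of dimension $2n$ has weights $\pm\lambda_1,\dots,\pm\lambda_n$. It has critical values when $\lambda_n\ne0$, and none on the \emph{wall} $\lambda_n=0$. On some components of the wall it splits as $W\oplus\xi$ with $\dim W=2n-1$. These are the parameters of theta lifts from $\Sp_{2n-2}$, up to twist. For $n=1$ the splitting is $1\oplus\eps_K$, and for $n=2$ one such splitting is $\Ad^0\rho_F\oplus1$.

Gross and Dasgupta compare circular units with elliptic units and with Beilinson--Flach units. We do not use an analogue of these units for larger $n$. We reduce every $n$ to $n=1$.

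\section*{Main results related to a factorization in every rank}

Fix $n\ge2$ and a prime $p>2n+1$. Let $\bs$ be a Hida family of Siegel cusp forms of genus $n-1$, that is, an irreducible component of the ordinary Hecke algebra. Its ring $\II$ is finite over the weight algebra $\Lambda_{n-1}$. Let $W$ be its standard Galois representation, of dimension $2n-1$. On the decomposition group $G_p$ it is triangular, with diagonal characters
\[
\delta_1,\dots,\delta_{n-1},\ 1,\ \delta_{n-1}^{-1},\dots,\delta_1^{-1}.
\]
Let $W^{>0}\subset W^{\ge0}$ be the steps of dimensions $n-1$ and $n$ in this flag. Let $\xi$ be a Dirichlet character with
\[
\xi^2=1,\qquad \xi(-1)=(-1)^n,\qquad \xi(p)=1.
\]
We use the following hypotheses.

\begin{enumerate}[leftmargin=2cm,align=left]
\item[\textsc{IRR}] The residual representation $\overline W$ is absolutely irreducible, and $\overline W(G_{\Q^{\rm ab}})$ contains an element with distinct eigenvalues.
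\item[\textsc{$p$-Dis}] The $2n-1$ diagonal characters are residually distinct.
\item[\textsc{ST}] Either $\xi\ne1$, or the image under $W$ of inertia at some prime $\ell\ne p$ contains a regular unipotent element.
\item[\textsc{TOR}] The Selmer groups $\Sel(\wedge^2W)$ and $\Sel(W\xi')$ of Section \ref{selmer} vanish over $\Frac\II$, for every $\xi'$ unramified at $p$ with $\xi'^2=1$ and $\xi'(-1)=(-1)^n$.
\end{enumerate}

We next fix the meaning of ``$p$-adic $L$-function''. Let $N$ be a sufficiently divisible integer prime to $p$, let $S$ be the set of places dividing $Np\infty$, and put $Z=\mathrm{Gal}(\Q(\mu_{Np^\infty})/\Q)$. Let $\eps$ be the cyclotomic character. Consider a family $\rho$ over a domain $R$, a $G_p$-stable subspace $\rho^+$, a parity, and $s\in\{0,1\}$. A \emph{$p$-adic $L$-function} for these data is a non-zero fraction $\LL$ of elements of $R[[Z]]$, viewed as a function of the characters $\nu$ of $Z$ of that parity, such that
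\begin{equation}\label{INT}\tag{INT}
\LL(z,\chi\eps^s)=c(z)\,\gamma(s,\rho_z^+\otimes\chi)^{-1}L^S(s,\rho_z\otimes\chi).
\end{equation}
Here $z$ runs over the regular classical points outside a proper closed subset, and $\chi$ over almost all finite order characters with $\chi\eps^s$ of the given parity. The factor $\gamma$ is the local $\gamma$-factor at $p$, and $c(z)$ is independent of $\chi$. This is the recipe of Coates and Perrin-Riou with the period left free, so it determines $\LL$ up to $(\Frac R)^\times$. We write $\propto$ for equality up to a non-zero factor independent of $\nu$.

We use the following data. The representation $V$ is given by Theorem \ref{existence}.
\[
\begin{array}{l|ccc}
 & \LL_V^\pm(\nu) & \LL_W^\pm(\nu) & L_p(\xi\nu)\\ \hline
\text{sign }+\ (\xi\nu\text{ even}) & V^+,\ s=1 & W^{>0},\ s=0 & \xi,\ s=1\\
\text{sign }-\ (\xi\nu\text{ odd}) & V^+,\ s=0 & W^{\ge0},\ s=1 & 0,\ s=0
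\end{array}
\]
The functions $\LL_W^\pm$ are the standard $p$-adic $L$-functions of Liu \cite{Li} and Liu--Rosso \cite{LR}. The function $L_p$ is that of Kubota and Leopoldt on odd characters, and its reflection by the functional equation on even ones.

Write $\Lambda_n=\Lambda_{n-1}[[X]]$, so that $X=0$ is the wall.

\begin{Theorem}\label{existence}
Assume \textsc{IRR}, \textsc{$p$-Dis}, \textsc{ST} and \textsc{TOR}. There are a domain $\JJ$, finite over $\Lambda_n$ and containing it, a surjection $\pi:\JJ\to\II$, and an irreducible orthogonal Galois representation $V$ of dimension $2n$ with traces in $\JJ$, with the following properties.
\begin{enumerate}
\item The localization of $\JJ$ at $\ker\pi$ is a discrete valuation ring with uniformizer $X$, and $\pi(\tr V)=\tr W+\xi$.
\item $V$ is ordinary with the universal weights. Write $V^+$ for the $n$-dimensional step of its flag.
\item Outside a proper closed subset, the regular specializations of $V$ come from cuspidal automorphic representations of $\GL_{2n}$.
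\item The $p$-adic $L$-functions $\LL_V^+$ and $\LL_V^-$ exist.
\end{enumerate}
\end{Theorem}

Our main result is the following.

\begin{Theorem}\label{main}
Assume \textsc{IRR}, \textsc{$p$-Dis}, \textsc{ST} and \textsc{TOR}. For each sign, $\LL_V^\pm$ can be scaled so that $\pi(\LL_V^\pm)$ is defined and non-zero. One then has
\[
\pi(\LL_V^\pm)(\nu)=c^\pm\cdot\LL_W^\pm(\nu)\cdot L_p(\xi\nu),
\]
where $c^\pm\in(\Frac\II)^\times$ is independent of $\nu$, including its tame part.
\end{Theorem}

Hypothesis \textsc{TOR} involves only critical motives, and it can be removed in the main cases of interest.

\begin{Theorem}\label{torsion}
Assume \textsc{IRR} and \textsc{$p$-Dis}. Then \textsc{TOR} holds in each of the following cases.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $p>2^n+2$ and the image of $\overline W$ contains $\Omega_{2n-1}(\mathbb F_p)$.
\item Some specialization of $W$ is $\Sym^{2n-2}\rho_f\otimes(\det\rho_f)^{1-n}$, where $f$ is an ordinary newform without complex multiplication, of weight at least $3$ and level prime to $p$.
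\end{enumerate}
\end{Theorem}

By \cite{NT} and \cite{Ar}, every $f$ as in (b) gives a Hida family of genus $n-1$. For a fixed $f$, \textsc{IRR} and \textsc{$p$-Dis} hold at all but finitely many ordinary primes. So Theorem \ref{main} has unconditional instances for every $n$.

\begin{Remark}
Since \eqref{INT} leaves the periods free, the constant $c^\pm$ has no intrinsic value. The content of Theorem \ref{main} is an exact formula for $\pi(\LL_V^\pm)(\nu)/\pi(\LL_V^\pm)(\nu')$. For $n=2$ and $\xi=1$ it recovers Theorem \ref{dasgupta} only up to such a constant, and only under our hypotheses.
\end{Remark}

\section*{Relation to the main conjectures and to earlier work}

The main conjectures, together with a factorization of Selmer groups as in \cite{Pa}, would predict Theorem \ref{main} up to a unit depending on $\nu$. Theorem \ref{main} says that this unit is constant. We neither assume nor prove a main conjecture.

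Here is the idea of the proof. Let $\beta$ be the character of an imaginary quadratic field $K$ in which $p$ splits. The parameter $W\beta\oplus\xi\beta\oplus\xi$ belongs to a Siegel cusp form of genus $n$ and weight $n$. It lies on two families,
\[
A:\ V\beta\oplus\xi,\qquad\qquad B:\ W\beta\oplus\Ind_K^\Q\psi .
\]
The doubling method gives one integral family of forms whose parts on $A$ and $B$ are multiples of their $p$-adic $L$-functions. We show that both parts have poles along the intersection. The poles must cancel, and Theorem \ref{gross} computes the polar term on $B$.

This argument needs $A$ and $B$ to be the only families through the intersection. That follows from the vanishing of a non-critical Selmer group, an analogue of Leopoldt's conjecture which we cannot prove. We avoid it by induction on the dimension of that group. Ramification at a suitable Taylor--Wiles prime lowers the dimension, and the factorization descends through the resulting congruences.

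Several ingredients come from elsewhere. Kramer-Miller \cite{KM} studied $p$-adic $L$-functions on crossing Hida families for $\GL_2$. The crossings at irregular weight one points, which are the case $n=1$ of our picture, were analysed in \cite{BDP,BMP}. Factorizations at weight one Eisenstein points are due to Shih--Wang and Polo--Rivero; see \cite{PR}. The doubling measure and its improved version, in the sense of Greenberg and Stevens, are due to Liu and Liu--Rosso. Shrinking Selmer groups with auxiliary primes goes back to Taylor--Wiles, Ramakrishna and Mazur--Rubin. Our condition on the prime is a triple Massey product; compare \cite{HPWW}. Lemma \ref{across} uses Mahnkopf's device \cite{Ma} of an Eisenstein series as the second factor in a Rankin--Selberg convolution.

We use Arthur's classification \cite{Ar} for $\Sp_{2g}$ freely. A proof of the weighted fundamental lemma on which it rests is given in the preprint \cite{HD}.

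\subsubsection*{Outline}
Section \ref{doubling} reviews the doubling measure and studies its residue. Section \ref{selmer} contains the Galois deformation theory. Theorem \ref{existence} is proved in Section \ref{sec-existence}, Theorem \ref{main} in Sections \ref{crossing} and \ref{sec-main}, and Theorem \ref{torsion} in Section \ref{sec-torsion}. The appendix proves three compatibilities between $p$-adic $L$-functions.

\subsubsection*{Terminology}
We fix $\overline\Q_p\cong\mathbb C$. The ring $\OO$ is the ring of integers of a finite extension $E$ of $\Q_p$, enlarged when needed. Uniformizers correspond to geometric Frobenius elements. Choose $\tau\in I_p$ and $\phi\in G_p$ corresponding to $1+p$ and $p$.

The algebra $\Lambda_g$ parametrizes the restrictions of $\delta_1,\dots,\delta_g$ to $I_p$, and $X=\delta_n(\tau)-1$. In scalar weight $k$, the character $\delta_i\eps^{i-k}$ has finite order on $I_p$. A point is \emph{regular} if $\delta_i=\eps^{\lambda_i}$ on $I_p$, with $\lambda_i-\lambda_{i+1}\ge2$ and with $\lambda_g\geq 2$ large enough for Hida's control theorem. Regular points are Zariski dense.

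A \emph{branch} is the set of characters of $Z$ with a given restriction to the torsion subgroup. We put $\vartheta(\nu)=\nu(\tau)-\eps(\tau)$. All $\gamma$-factors use one additive character. Changing it multiplies both sides of Theorem \ref{main} by the same function.

\section{Review of the doubling method}\label{doubling}

\subsection{Hida families}
Let $M_g$ be the module of ordinary $\Lambda_g$-adic cusp forms of genus $g$ and tame level $\Gamma(N)$. It is finite free, satisfies the $q$-expansion principle, and specializes to classical cusp forms in regular weights \cite{Hi}. We always localize at a maximal ideal of the algebra of unramified Hecke operators and $U_p$-operators. Let $\TT_g$ be the $\Lambda_g$-algebra generated by the unramified operators. It is reduced and torsion-free.

At a regular point the Arthur parameter is generic. The standard Galois representation is then self-dual, pure, ordinary, and compatible with the local Langlands correspondence; see \cite{Ar}, \cite[\S2.1]{BLGGT} and \cite{Ca}. The same holds for any cohomological ordinary cusp form whose Galois representation is irreducible. The traces glue to a pseudocharacter whose values generate $\TT_g$.

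\subsection{The kernels}
Let $\mathcal E(s,\chi)$ be the Siegel Eisenstein series on $\Sp_{4g}$, normalized so that its doubling integral represents $L^S(s,\Pi\otimes\chi)$. Following \cite{Li,LR}, we use the following local sections.
\begin{itemize}
\item At $\infty$, the section of scalar weight $k$, where $\chi(-1)=(-1)^k$.
\item At the primes dividing $N$, a section supported on the open orbit of $\Sp_{2g}\times\Sp_{2g}$. It is given by a locally constant function $h:\prod_{\ell\mid N}\Sp_{2g}(\Z_\ell)\to\Z$.
\item At $p$, the section supported on the big cell with Fourier transform
\[
\Phi\begin{pmatrix}T_1&B/2\\{}^tB/2&T_2\end{pmatrix}=1_{T_1\equiv T_2\equiv0\ (p)}\cdot\chi_p(\det B)\,\varphi_\kappa(B).
\]
Here $\varphi_\kappa$ is supported on the integral matrices whose leading minors are units. It is the product of characters of these minors that produces the nebentypus $\kappa$.
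\end{itemize}
Only non-degenerate $T$ occur in the Fourier expansion. Take $h=1_{\Gamma(N)}$, $\chi^2\ne1$ and $s=g+1-k\le0$. Then $\mathcal E(s,\chi)$ is holomorphic, and up to a constant its coefficient at $T>0$ is
\begin{equation}\label{coeff}
\Phi_N(T)\,\Phi(T)\,L^S(s,\chi\eps_T)\prod_{\ell\notin S}F_{T,\ell}(\chi(\ell)\ell^{-s-g}).
\end{equation}
Here $\eps_T$ is the quadratic character of discriminant $(-1)^g\det T$, which is trivial at $p$. The factor $\Phi_N(T)$ is zero or a root of unity, and $F_{T,\ell}\in\Z[x]$ equals $1$ for almost all $\ell$. For $k=g+1$ and $s=1$ the same formula holds with the extra $p$-adic unit $\det(T)^{1/2}$; see \cite[\S16]{Sh2}. In that case we multiply the series by $\gamma(1,\chi)^{-1}$.

In both cases the $L$-value in \eqref{coeff} is interpolated by $L_p(\eps_T\nu)$ at $\nu=\chi\eps^s$. Restrict to $\Sp_{2g}\times\Sp_{2g}$ and apply the ordinary projector. This gives functions
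\[
\KK_h(\nu)\quad(\nu\text{ of parity }(-1)^{g+1}),\qquad \KK'_h(\nu)\quad(\nu\text{ of parity }(-1)^{g}),
\]
from $s\le0$ and from $s=1$ respectively. They lie in $(M_g\otimes M_g)[[Z]]$ after multiplication by a fixed non-zero-divisor of $\OO[[Z]]$. For $\KK_h$ this factor can be taken to be $\vartheta$. A general $h$ is a sum of translates of functions $1_{\Gamma(N^a)}$, so the same integrality holds for it. We omit $h$ when it is $1_{\Gamma(N)}$. Hecke operators act on the first variable.

\begin{lemma}\label{local}
Let $\Pi$ be cuspidal and holomorphic of weight $k$, with $k+s>g$. Let $J$ be the ordinary part, of nebentypus $\kappa$, of the normalized Jacquet module of $\Pi_p$ for the Borel subgroup. Let $\mu_i$ be the action on $J$ of the $i$-th coordinate of the torus. Identify $\Pi\otimes\Pi^\vee$ with operators on $\Pi$. Then the ordinary $\Pi$-component of the restriction of $\mathcal E(s,\chi)$ is
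\[
c_s\,L^S(s,\Pi\otimes\chi)\cdot\Pi_N(h)\otimes\prod_{i=1}^g\gamma(s,\mu_i\chi)^{-1},
\]
where $c_s\ne0$ is independent of $\chi$.
\end{lemma}

\begin{proof}
This is Liu's computation \cite{Li}. We recall it because we need it when $J$ is not semisimple.

By the doubling identity, the $\Pi$-component is $L^S(s,\Pi\otimes\chi)\bigotimes_{v\in S}\Pi_v(f_v)$. Here $f_v$ is the section on the open orbit, which is a copy of $\Sp_{2g}(\Q_v)$. At $\infty$ one obtains the integral of $\det(1-\overline ww)^{(k+s-g)/2-1}$ over the bounded symmetric domain. It converges and is positive.

At $p$, the big cell meets the orbit in $U\cdot\GL_g\cdot U^-$, where $U$ is the Siegel unipotent radical. The dependence of $f_p$ on $U$ and $U^-$ is through characteristic functions of lattices. Put $\varphi=\chi_p(\det)\varphi_\kappa$. By Casselman's duality for Jacquet modules, the image of $\Pi_p(f_p)$ in the endomorphisms of the normalized Jacquet module $J_U$ is a constant times
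\[
\int\widehat\varphi(a)\,\chi(\det a)\,|\det a|^{s+(g-1)/2}J_U(a)\,d^\times a .
\]
The Godement--Jacquet functional equation turns this into
\[
\gamma(s,J_U\otimes\chi)^{-1}\int_{\GL_g(\Z_p)}\varphi_\kappa(B)\,J_U({}^tB^{-1})\,dB,
\]
where the $\gamma$-factor acts through the Bernstein centre. The last integral does not involve $\chi$. By Casselman's duality for $\GL_g$, its image in the endomorphisms of $J$ is a non-zero scalar.
\end{proof}

\begin{proposition}[Liu, Liu--Rosso]\label{kernel}
Let $C$ be an irreducible component of $\TT_g$, with Galois representation $\rho_C$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The $C$-part of $\KK_h(\nu)$ is $\LL_C(\nu)\,\theta_{C,h}$. Here $\LL_C$ is a $p$-adic $L$-function for $(\rho_C,\rho_C^{>0},s=0)$, non-zero on every branch of its parity. The tensor $\theta_{C,h}$ is independent of $\nu$, and is non-zero for $h=1_{\Gamma(N)}$.
\item If a prime $q$ is added to $S$ and $h$ is multiplied by $1_{\Sp_{2g}(\Z_q)}$, then $\KK_h$ and $\KK'_h$ are multiplied by $\det(1-\nu(\Frob_q)\rho(\Frob_q))$.
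\item Let $g=n$, and let $\nu_X$ be the $\Lambda_n$-valued character deforming $\xi\eps$ that equals $\eps\delta_n^{-1}$ on $I_p$. There is a meromorphic family $\KK^*$ of ordinary forms, not necessarily cuspidal, with
\[
\KK_C(\nu_X)=(1-\delta_n(\phi)^{-1})\,\KK^*_C .
\]
The family $X\KK^*$ is regular at the characteristic zero points of $X=0$. Every non-cuspidal eigensystem in $\KK^*$ contains a summand $\eta\oplus\eta^{-1}$ with $\eta$ a character.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) is the interpolation theorem of \cite{LR}. Quadratic tame characters are excluded there only to avoid the pole, as its authors point out. Lemma \ref{local} shows that the tensor is the same on all branches. The function $\LL_C$ is non-zero on each branch because $L$-functions do not vanish at the edge of the critical strip. Part (b) follows from Lemma \ref{local}.

The family in (c) is the improved measure of \cite{LR}, obtained by dropping the condition that $\det B$ be a unit. The displayed identity compares their two interpolation formulas. The last assertion follows from their fundamental exact sequence, whose boundary term consists of Klingen eigensystems.

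It remains to bound the pole. In a Fourier coefficient of corank $j$, the $L$-factors are $L^S(2n+3-2k-2i,\chi^2)$ for $1\le i\le(j+1)/2$, together with $L^S(n+1-k-j/2,\chi\eps_T)$ when $j$ is even; see \cite[\S16]{Sh2}. At $k=n$, at most one of their $p$-adic interpolations has a pole, and that pole is simple.
\end{proof}

\subsection{The residue}
Let $\sigma$ be an ordinary cuspidal eigenform of genus $n-1$ and scalar weight $n$. Assume that its Galois representation $W_\sigma$ is irreducible and satisfies \textsc{ST}. Assume also:
\begin{equation}\label{GEN}\tag{GEN}
\text{the $2n-2$ characters $(\delta_i\eps^{i-n})^{\pm1}$ of $I_p$ are distinct.}
\end{equation}
For a quadratic character $b\ne1,\xi$ that is unramified at $p$, put
\[
y_b(\sigma)=W_\sigma b\oplus\xi b\oplus\xi .
\]
We regard this as an ordinary eigensystem of genus $n$ and weight $n$, with characters $b\delta_1,\dots,b\delta_{n-1},b$. Let $\mathcal R$ be the value of $\vartheta\KK$ at $\nu=\xi\eps$, in genus $n$.

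\begin{proposition}\label{residue}
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $N$ is sufficiently divisible, the specialization of $\mathcal R$ at the weight of $y_b(\sigma)$ has a non-zero component at $y_b(\sigma)$.
\item If $\mathcal R_C\ne0$, then $L^S(s,\rho_z\otimes\xi)$ has a pole at $s=1$ for all regular points $z$ of $C$ outside a proper closed subset.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The residue is classical.} The residue of $L_p(\eps_T\nu)$ at $\xi\eps$ is a fixed non-zero number if $\eps_T=\xi$, and is zero otherwise.

Compare this with the complex residue at $s=1$ of $\mathcal E(s,\xi)$ in weight $k=n$. It is also supported on the $T$ with $\eps_T=\xi$, and these have an even number $j$ of negative eigenvalues. The archimedean Whittaker function has parameters $(n+\frac12,\frac12)$ and contains the factor $\Gamma_j(\frac12)^{-1}$, which vanishes for $j\ge2$. For $T>0$ it is a constant times the holomorphic exponential \cite[\S4]{Sh1}. So in weight $n$, with any nebentypus, $\mathcal R$ is a non-zero multiple of the ordinary projection of the restriction of $\mathrm{Res}_{s=1}\mathcal E(s,\xi)$.

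\emph{Proof of (b).} In a regular weight, $\mathcal R$ is obtained in the same way after applying Maass--Shimura operators, which multiply the coefficients by minors of $B$ \cite{Li}. This changes only the archimedean section. The local doubling integrals of a tempered representation converge at $s=1$. A non-zero component at $z$ therefore forces a pole of $L^S(s,\rho_z\otimes\xi)$.

\emph{A cusp form with parameter $y_b(\sigma)$.} This parameter is generic. Its component group $\mathcal S$ consists of the signs $(s_1,s_2,s_3)$ on the three summands with $s_1s_2s_3=1$.

The holomorphic representation of $\Sp_{2n}(\mathbb R)$ of scalar weight $n$ is a limit of discrete series. Its parameter has weights $\pm1,\dots,\pm(n-1)$ and three sign characters, of parities $(-1)^{n-1}$, $(-1)^n$, $(-1)^n$. This is the archimedean parameter of $y_b(\sigma)$ for either parity of $b$.

We claim that $\mathcal S$ injects into the product of the local component groups at the finite places. Suppose that at an unramified prime exactly one of $b,\xi b,\xi$ takes the value $1$, say the $i$-th. Then the determinant on the $(-1)$-eigenspace of Frobenius detects $s_i$. If $\xi\ne1$, this detects all three signs. If $\xi=1$, it detects $s_3$, and the prime given by \textsc{ST} detects $s_1$.

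We may therefore choose the finite components so that Arthur's multiplicity formula is satisfied. This gives a holomorphic $\Pi$ of weight $n$ in the discrete spectrum. It is cuspidal because it is tempered at $\infty$.

\emph{Proof of (a).} The function
\[
L^S(s,\Pi\otimes\xi)=L^S(s,W_\sigma b\xi)\,L^S(s,b)\,\zeta^S(s)
\]
has a simple pole at $s=1$. By Lemma \ref{local}, it remains to show that $\prod_i\gamma(1,\mu_i)^{-1}$ is non-zero on $J$.

By \eqref{GEN}, $\Pi_p$ is irreducibly induced from $\GL_1^{n-1}\times\SL_2$. Its $\SL_2$-factor $\pi_0$ is a constituent of the unitary principal series of $b_p$, and $J$ is the Jacquet module of $\pi_0$. The first $n-1$ factors are non-zero Gauss sums. The last is $(1-\alpha^{-1})(1-\alpha/p)^{-1}$, where $\alpha=\mu_n(p)$.

If $b(p)=-1$, then $\alpha=-1$. If $b(p)=1$, the principal series is irreducible, so its Jacquet module is a non-split extension and $\alpha$ is a non-trivial unipotent operator. In both cases the last factor is non-zero.
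\end{proof}

\section{Selmer groups and deformations}\label{selmer}

\subsection{Selmer groups}
Let $W$ be an ordinary orthogonal deformation of $\overline W$, and let $\xi'$ be unramified at $p$ with $\xi'^2=1$. Put
\[
H^1_{\ge0}(W\xi')=\ker\big(H^1(G_S,W\xi')\to H^1(G_p,(W/W^{\ge0})\xi')\big).
\]
A class in this group has a \emph{middle component} in $H^1(G_p,\xi')$. Let $\Sel(W\xi')$ consist of the classes whose middle component is unramified.

Write $\g=\mathfrak{so}(W)=\wedge^2W$, with Borel subalgebra $\mathfrak b$ and nilradical $\mathfrak n$ given by the flag. Let $\Sel(\g)$ consist of the classes that come from $H^1(G_p,\mathfrak b)$ and are unramified in $\mathfrak b/\mathfrak n$.

Let $K$ be an imaginary quadratic field in which $p$ splits. Restrict a non-zero anticyclotomic homomorphism $G_K\to\Q_p$ to $G_p$, and let $\ell_K$ be the quotient of its values at $\phi$ and $\tau$. Write $p^a=\varpi\overline\varpi$, where $\overline\varpi$ generates a power of the conjugate prime. Class field theory gives
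\[
\ell_K=\frac{2\log_p\overline\varpi}{a\log_p(1+p)}\ne0 .
\]
Distinct fields have distinct $\ell_K$, since no positive power of $\overline\varpi$ is rational. Let $\Sel_K(W\xi)$ consist of the classes whose middle component $f$ satisfies $f(\phi)=\ell_Kf(\tau)$. With integral coefficients we clear the denominator of $\ell_K$.

For a pure $W$ over $E$, none of these groups depends on $S$, because all local classes away from $p$ are unramified.

Now let $W$ be defined over a complete Noetherian local $\OO$-algebra $R$. Replace $W$ or $\g$ by its tensor product with an $R$-module $P$. By \textsc{IRR} and \textsc{$p$-Dis}, each group becomes a left exact functor of $P$. It is therefore of the form $\Hom_R(\mathcal X,P)$ for a finitely generated $R$-module $\mathcal X$, which we call its \emph{Selmer module}. In particular, vanishing is a Zariski open condition.

\subsection{Admissible forms}
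Fix an even quadratic character $\beta'$ with $\beta'(p)=-1$. By \textsc{TOR}, the group $H^1_{\ge0}(W\xi)$ has dimension at most one over $\Frac\II$. So $\Sel_K(W\xi)$ vanishes over $\Frac\II$ for all $K$ with at most one exception. Fix such a $K$, ramified at some prime where $W$ and $\xi$ are unramified. Let $\beta$ be its character.

An ordinary cuspidal eigenform $\sigma$ of genus $n-1$, scalar weight $n$ and any tame level is \emph{admissible} if:
\begin{itemize}
\item it has residual representation $\overline W$ and residual characters $\overline\delta_i$;
\item it satisfies \eqref{GEN} and \textsc{ST};
\item $\Sel(\wedge^2W_\sigma)$, $\Sel(W_\sigma\xi)$, $\Sel(W_\sigma\xi\beta')$ and $\Sel_K(W_\sigma\xi)$ vanish.
\end{itemize}
Its \emph{defect} is
\[
r(\sigma)=\dim H^1_{\ge0}(W_\sigma\xi\beta).
\]
This is the non-critical group mentioned in the introduction. Since $\Sel(\wedge^2W_\sigma)=0$, the algebra $\TT_{n-1}$ is \'etale over $\Lambda_{n-1}$ at $\sigma$. So $\sigma$ lies on a unique Hida family.

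\begin{lemma}\label{dense}
Admissible forms are Zariski dense in $\bs$.
\end{lemma}

\begin{proof}
Points of scalar weight $n$ satisfying \eqref{GEN} are dense. The Selmer conditions and \textsc{ST} hold on a dense open set. By Proposition \ref{kernel}(a), a general point of weight $n$ occurs in $\KK(\chi)$ for some $\chi$ of finite order, and this is a classical form.

The point is cuspidal. Indeed, a non-cuspidal eigensystem has the eigenvalue $1$ at least three times on every element of $G_{\Q^{\rm ab}}$, contrary to \textsc{IRR}.
\end{proof}

\subsection{Deformations of $y_b(\sigma)$}
Let $\sigma$ be admissible, write $W=W_\sigma$, and take $b\in\{\beta,\beta'\}$. Let $H$ be a Hall prime-to-$p$ subgroup of the prosolvable group $G_p$. For $0<|j|<n$, let $E_j\in\OO[[H]]$ be the idempotent of the Teichm\"uller lift of $b\overline\delta_j$, where $\delta_{-j}=\delta_j^{-1}$. Let $E'$ be the idempotent of the trivial character, and put $E_0=1-\sum E_j$. Order the indices as $1,\dots,n-1,0,1-n,\dots,-1$. For $g\in G_p$ put
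\[
Y(g)=E_0(g-g^{-1})E_0,\qquad d=\delta_n(\tau)-\delta_n(\tau)^{-1}\in X\Lambda_n^\times .
\]

Let $R_b$ be the quotient of the universal pseudodeformation $\Lambda_n$-algebra of the reduction of $y_b(\sigma)$, on $G_S$, by the following relations. An equation $x=0$ in the group algebra means that $\tr(xg)=0$ for all $g$.
\begin{enumerate}[label=(R\arabic*)]
\item $\tr g=\tr g^{-1}$ for all $g$.
\item $E_igE_j=0$ for $g\in G_p$ and $i$ after $j$. Also $E_jgE_j=\delta_j(g)E_j$ for $g\in I_p$ and $j\ne0$.
\item $\tr\big(Y(\tau)^2\big)=2d^2$, and $\tr\big(Y(\tau)^2\big)\tr\big(Y(\phi)^2\big)=\big(\tr Y(\tau)Y(\phi)\big)^2$.
\item If $b=\beta'$, then $\tr(E'g)=1$ for $g\in G_p$.
\end{enumerate}
These hold in every self-dual ordinary representation with the given residual data. For (R3), note that $E_0gE_0$ is triangular with diagonal $(\delta_n(g),1,\delta_n(g)^{-1})$. Hence $R_b$ surjects onto the corresponding $\TT_n$.

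Let $\widehat R$ and $\hL$ be the completed local rings of $R_b$ and $\Lambda_n$ at $y_b(\sigma)$. Let $\m$ be the maximal ideal of $\widehat R$. The quotient $\mathfrak E$ of the group algebra over $\widehat R$ by the kernel of the trace is a generalized matrix algebra \cite[\S1.4]{BC}. It is finite over $\widehat R$ by \cite{WE}. By (R1), inversion induces an anti-involution $*$ of $\mathfrak E$.

Write $E_0=f_1+f_2+f_3$, where the $f_i$ are orthogonal self-adjoint idempotents of rank one belonging to the three summands. To obtain them, symmetrize any lifts and apply the usual polynomial iteration. For $b=\beta'$ take $f_3=E'$. Put $A_{ij}=f_i\mathfrak Ef_j$, and write $x_{ij}=f_ixf_j$. Then
\[
A_{ii}=\widehat R,\qquad A_{ij}^*=A_{ji},\qquad A_{ij}A_{ji}\subset\m\quad(i\ne j).
\]
Since the trace is faithful, $A_{ij}A_{ji}=0$ implies $A_{ij}=0$. Since $Y(g)^*=-Y(g)$, the diagonal entries of $Y(g)$ vanish.

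Let $\{i,j,k\}=\{1,2,3\}$. By \cite[Theorem 1.5.5]{BC} and (R2), the linear functionals on $A_{ij}/(\m A_{ij}+A_{ik}A_{kj})$ inject into
\begin{equation}\label{ext}
H^1_{\ge0}(W\xi),\qquad H^1_{\ge0}(W\xi b),\qquad H^1(G_S,b)
\end{equation}
for $(i,j)=(1,2)$, $(1,3)$, $(2,3)$ respectively. The middle component of the resulting class is the functional applied to $g_{ij}$.

We also use the following fact.
\begin{equation}\label{diag}
\text{The ideals $A_{ij}A_{ji}$ for $i\ne j$, and the maximal ideal of $\hL$, generate $\m$.}
\end{equation}
Indeed, modulo these ideals the pseudocharacter is a sum of three self-dual ones. The two characters are constant. The third summand is an ordinary orthogonal deformation of $Wb$ with fixed weights. It is trivial to first order because $\Sel(\wedge^2W)=0$.

\begin{proposition}\label{onebranch}
Let $b=\beta'$. Then $\widehat R$ is a quotient of $\hL$. Its pseudocharacter is the sum of $\xi$ and a pseudocharacter of dimension $2n$ whose reducibility ideal is $(X^2)$.
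\end{proposition}

\begin{proof}
We have $H^1(G_S,\beta')=0$, because a real quadratic field has only one $\Z_p$-extension. So $A_{23}=A_{21}A_{13}$.

Put $I=A_{31}A_{13}$. Since $\Sel(W\xi\beta')=0$, the entries $g_{13}$ with $g\in G_p$ generate $A_{13}$. Apply (R4) to $g$, $g'$ and $gg'$ in $G_p$, and use (R2). This gives
\[
g_{31}g'_{13}=-g_{32}g'_{23}\in A_{31}A_{12}A_{21}A_{13}\subset\m I .
\]
So $I=0$, and $A_{13}=A_{23}=0$.

Since $\Sel(W\xi)=0$, the element $Y(\tau)_{12}$ generates $A_{12}$. By (R3), $A_{12}A_{21}=(d^2)$. Now apply \eqref{diag}.
\end{proof}

\begin{proposition}\label{twobranches}
Let $b=\beta$, and assume $r(\sigma)=0$. There are $u,v\in\widehat R$ with $uv=0$ and $u+v=-d^2$, such that $\widehat R/(u)$ and $\widehat R/(v)$ are quotients of $\hL$.

Over $\widehat R/(v)$ the pseudocharacter has $\xi$ as a summand. Over $\widehat R/(u)$ it is that of $W\beta\oplus\Ind_K^\Q\psi$. Here $W$ varies in the Hida family of $\sigma$, and $\psi$ is the anticyclotomic deformation of $\xi|_{G_K}$ with $\psi(\tau)=1+X$.
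\end{proposition}

\begin{proof}
Since $r(\sigma)=0$, we have $A_{13}=A_{12}A_{23}$. It follows from \eqref{ext} that $a=Y(\tau)_{12}$ generates $A_{12}$ and that $a'=Y(\tau)_{23}$ generates $A_{23}$. Put $u=aa^*$ and $v=a'a'^*$.

Write the $(1,2)$, $(2,3)$ and $(1,3)$ entries of $Y(g)$ as $f(g)a$, $f'(g)a'$ and $f''(g)aa'$, with $f(\tau)=f'(\tau)=1$. Then
\[
\tr Y(g)Y(g')=-2\big(u\,f(g)f(g')+v\,f'(g)f'(g')+uv\,f''(g)f''(g')\big).
\]
By the Cauchy--Binet formula, the second relation in (R3) becomes
\[
uv\,\big((f(\phi)-f'(\phi))^2+w\big)=0\qquad\text{for some }w\in(u,v).
\]
Suppose $a$ and $a'$ are non-zero. Then $f'(\phi)\equiv\ell_K$ modulo $\m$, while $f(\phi)\not\equiv\ell_K$ because $\Sel_K(W\xi)=0$. So $uv=0$ in all cases. The first relation in (R3) now gives $u+v=-d^2$.

The claim about quotients of $\hL$ follows from \eqref{diag}. Modulo $v$, the third summand splits off. Finally, $W\beta\oplus\Ind\psi$ defines a $\hL$-algebra map $\widehat R/(u)\to\hL$, which must be an isomorphism.
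\end{proof}

\section{Theorem \ref{existence}}\label{sec-existence}

Choose an admissible $\sigma$ in $\bs$, and put $y=y_{\beta'}(\sigma)$. The argument below applies to the Hida family through any admissible form.

By Proposition \ref{residue}(a), $y$ is a point of $\TT_n$. Since $\TT_n$ is torsion-free, Proposition \ref{onebranch} shows that $R_{\beta'}$ and $\TT_n$ both have completed local ring $\hL$ at $y$. Let $C$ be the unique component through $y$, and let $\JJ$ be its ring. Its Galois representation is $V\beta'\oplus\xi$, with $V$ ordinary and orthogonal. The representation $V$ is irreducible, since its reducibility ideal is non-zero.

The family $W\beta'\oplus\xi\beta'\oplus\xi$ defines a surjection $R_{\beta'}\to\II$. It factors through $\JJ$, because it does so after localization at $y$. This defines $\pi$, whose kernel is generated by $X$ near $y$. We have proved (1) and (2).

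Proposition \ref{residue}(a) gives $\mathcal R_C\ne0$. By part (b) of that proposition, $\xi$ is a summand of the Arthur parameter at a general regular point. The complementary summand has irreducible Galois representation, so it is cuspidal. This proves (3).

For (4), Proposition \ref{kernel}(a) allows us to define
\begin{equation}\label{defV}
\LL_V^-(\beta'\nu)=\LL_C(\nu)/L_p(\xi\nu)\qquad(\xi\nu\text{ odd}).
\end{equation}
The functional equation of Lemma \ref{fe} then gives $\LL_V^+$. \qed

\medskip
In genus $n-1$, Proposition \ref{kernel}(a) gives $\LL_W^+$, and Lemma \ref{fe} gives $\LL_W^-$. Apply Lemma \ref{local} with $s=0$ and $s=1$ at the dense set of classical points of weight $n$. The complex functional equation then shows:
\begin{equation}\label{right}
\text{the $\bs$-part of $\KK'_h(\nu)$ is $\LL_W^-(\nu)\,\theta'_h$, and $\theta'_h\ne0$ for $h=1_{\Gamma(N)}$.}
\end{equation}

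\section{Crossing families}\label{crossing}

\begin{proposition}\label{base}
Let $\sigma$ be admissible with $r(\sigma)=0$. Then the conclusion of Theorem \ref{main} holds for the Hida family through $\sigma$.
\end{proposition}

\begin{proof}
Put $x=y_\beta(\sigma)$. By Proposition \ref{twobranches}, at most two components of $\TT_n$ pass through $x$. They are $A$, where $v=0$, and $B$, where $u=0$. They meet only along $X=0$.

Extend scalars to $\hL$ and take the part of $\KK$ at $x$. By Proposition \ref{residue}(a), it has a Fourier coefficient $k(\nu)$ such that $(\vartheta k)(\xi\eps)$ is a unit of $\hL$. Decompose
\[
k=k_A+k_B,
\]
where a term is zero if its component does not occur. Put $\mathcal A=\Lambda_n[[Z]]\otimes_{\Lambda_n}\hL$. Then $\vartheta k$ lies in $\mathcal A$, while $\vartheta k_A$ and $\vartheta k_B$ lie in $\mathcal A[1/X]$. Throughout the proof, $\xi\nu$ is odd.

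\emph{Step 1: the term on $B$.} Katz's measure is a $p$-adic $L$-function $\LL_K$ for $\Ind\psi$; see \cite[II.4.14]{dS}. Comparing interpolation formulas at regular points gives
\begin{equation}\label{kB}
k_B(\nu)=c_B\,\LL_W^+(\beta\nu)\,\LL_K(\nu),
\end{equation}
with $c_B$ independent of $\nu$. By Lemma \ref{grosslemma}, the product on the right is non-zero modulo $X$ on every branch. So $k_B$ has the same order along $X=0$ on all branches.

At regular points of $B$, the function $L^S(s,W\beta\xi)L^S(s,\psi\xi)$ is entire. Proposition \ref{residue}(b) gives $(\vartheta k_B)(\xi\eps)=0$.

\emph{Step 2: $k_B$ has a pole along $X=0$.} Suppose not. On the branch of $\xi\eps$ we then have $k_B\in\mathcal A$ and $\vartheta k_A\in\mathcal A$, and $(\vartheta k_A)(\xi\eps)$ is a unit.

Substitute $\nu=\nu_X$. Since $\vartheta(\nu_X)$ is a unit times $X$, the function $k_A(\nu_X)$ has a simple pole, while $k_B(\nu_X)$ is regular.

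The parameter $x$ has no summand $\eta\oplus\eta^{-1}$, so $\KK^*$ is cuspidal near $x$. By Proposition \ref{kernel}(c), its corresponding Fourier coefficient is
\[
\frac{k_A(\nu_X)}{1-\alpha_A^{-1}}+\frac{k_B(\nu_X)}{1-\alpha_B^{-1}},
\]
where $\alpha_A$ and $\alpha_B$ are the values of $\delta_n(\phi)$ on the two components.

On $A$, modulo $X$, the three middle characters of $G_p$ are trivial. So $\alpha_A\equiv1$ modulo $X$, and the first term has a pole of order at least two. On $B$ we have $\alpha_B=(1+X)^{\ell_K}$ with $\ell_K\ne0$, so the second term has at most a simple pole. This contradicts the regularity of $X\KK^*$.

\emph{Step 3: the poles cancel.} Let $j\ge1$ be the order of the pole of $k_B$. Since $k$ has no pole along $X=0$,
\begin{equation}\label{cancel}
X^jk_A\equiv-X^jk_B\not\equiv0\pmod X .
\end{equation}
In particular, $A$ occurs.

Write its Galois representation as $V'\beta\oplus\xi$. Then $V'\beta'\oplus\xi$ satisfies (R1)--(R4), so $V'=V$ by Proposition \ref{onebranch}. Therefore
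\[
k_A(\nu)=\LL'(\beta\nu)\,L_p(\xi\nu),
\]
where $\LL'$ is a $p$-adic $L$-function for $(V,V^+,s=0)$ on the characters of sign $+$. By Lemma \ref{across}, $\LL'\propto\LL_V^+$.

Combining \eqref{kB}, \eqref{cancel} and Lemma \ref{grosslemma}, we obtain
\[
\pi(\LL_V^+)(\beta\nu)\,L_p(\xi\nu)\ \propto\ \LL_W^+(\beta\nu)\,L_p(\xi\beta\nu)\,L_p(\xi\nu).
\]
Cancelling $L_p(\xi\nu)$ proves the formula for the sign $+$. Lemma \ref{fe} gives it for the sign $-$.
\end{proof}

\section{Theorem \ref{main}}\label{sec-main}

\subsection{A statement at one point}
Let $\sigma$ be admissible and put $y=y_{\beta'}(\sigma)$. Let $S$ contain the primes where $\sigma$, $\xi$, $\beta$ or $\beta'$ ramifies. Choose test functions $h$ and $h'$ in genus $n$ and $n-1$. For $\xi\nu$ odd, put
\[
k(\nu)=\KK_h(\nu),\qquad k'(\nu)=\KK'_{h'}(\beta'\nu)\,L_p(\xi\beta'\nu)\,L_p(\xi\nu),
\]
specialized at the weights of $y$ and $\sigma$ respectively. Define
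\[
\Xi(\nu,\nu')=k(\nu)\otimes k'(\nu')-k(\nu')\otimes k'(\nu).
\]
We clear the poles with a fixed non-zero-divisor, so that $\Xi$ is a measure on $Z\times Z$. Consider the statement
\begin{equation}\label{F}\tag{$\mathrm F_\sigma$}
\text{the $(y,\sigma)$-component of $\Xi$ is zero, for all $S$, $h$ and $h'$.}
\end{equation}

\begin{lemma}\label{pointwise}
If the conclusion of Theorem \ref{main} holds for the family through $\sigma$, then \eqref{F} holds. If \eqref{F} holds for all admissible $\sigma$ in $\bs$, then Theorem \ref{main} holds for $\bs$.
\end{lemma}

\begin{proof}
Both Hecke algebras are \'etale over weight space at the points in question. So the $(y,\sigma)$-component of $\Xi$ is a specialization of the same expression formed from $\pi(\KK_{h,C})$ and $\KK'_{h',\bs}$.

By \eqref{defV} and \eqref{right}, the factorization of sign $-$ makes that expression vanish. The choice of $S$ does not matter here, since adding unramified primes multiplies both sides by the same Euler factors.

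Conversely, take $h=h'=1_{\Gamma(N)}$. Then $\pi(\KK_C)\ne0$ by Proposition \ref{residue}(a), and $\KK'_{\bs}\ne0$ by \eqref{right}. The expression vanishes identically by Lemma \ref{dense}. This is the factorization of sign $-$, and Lemma \ref{fe} gives the other sign.
\end{proof}

We prove \eqref{F} for all admissible $\sigma$ by induction on $r(\sigma)$. Proposition \ref{base} is the case $r(\sigma)=0$. From now on $r=r(\sigma)\ge1$, and $S$, $h$, $h'$ are fixed. Write $W=W_\sigma$ and $M=W\xi\beta$, taken over $\OO$.

\subsection{Choosing the auxiliary primes}
Fix a class $c\in H^1_{\ge0}(M)$ of infinite order. Suppose that an element $F$ acts on $\overline W$ with distinct eigenvalues, and that $\overline\alpha\ne1$ is one of them. Let $H_F\in\g$ be the difference of the projectors onto the eigenlines lifting $\overline\alpha$ and $\overline\alpha^{-1}$.

\begin{lemma}\label{primes}
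There is a constant $C_0$ with the following property. For every $m$ there are a prime $q\notin S$ and an eigenvalue $\overline\alpha\ne1$ of $\overline W(\Frob_q)$ such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $q\equiv1\pmod{p^m}$, $\xi\beta(q)=-1$, and $\overline W(\Frob_q)$ has distinct eigenvalues.
\item Let $\widetilde W$ be an ordinary orthogonal deformation of $W$ to the square-zero extension $\OO\oplus(E/\OO)$, with the same weights and unramified outside $S\cup\{q\}$. Suppose that a tame generator at $q$ acts as $1+\lambda H_{\Frob_q}$, with $\lambda\in E/\OO$. If $a\in\OO$ and $ac$ lifts to $H^1_{\ge0}(\widetilde W\xi\beta)$, then $p^{C_0}a\lambda=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{A dual class.} Complex conjugation has trace $(-1)^{n-1}$ on $W$ by \cite{Ta}. So its fixed space on $M$ has dimension $n=\dim M^{\ge0}$. By purity and \eqref{GEN}, the other terms in the Greenberg--Wiles formula vanish. The dual Selmer group therefore also has dimension $r$.

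Choose a class $d$ of infinite order in it. We represent $c$ and $d$ by cocycles whose restrictions to $G_p$ take values in $M^{\ge0}$ and $M^{>0}(1)$. At each finite $\ell\in S\setminus\{p\}$ we have $d=\partial m_\ell$ for some $m_\ell$.

\emph{A cochain.} Form $c\cup d$ with values in $\wedge^2M(1)=\g(1)$. It is locally trivial over $E$. At $p$ this holds because it takes values in $\mathfrak n(1)$, and $H^2(G_p,\mathfrak n(1))=0$. Since $\Sel(\g)=0$, Poitou--Tate duality shows that $c\cup d=\partial z$ for a cochain $z$ on $G_S$.

Put $z_\ell=z+c\cup m_\ell$, and let $z_p$ be $z$ modulo $\mathfrak n(1)$. These are local cocycles. Together they define a functional on the sum of the local conditions defining $\Sel(\g)$. Again because $\Sel(\g)=0$, every such functional comes from $H^1(G_S,\g(1))$. We change $z$ by a cocycle so that the functional is zero over $E$. We then scale $d$, $z$ and the $m_\ell$ to be integral.

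\emph{The prime.} Consider elements $F\in G_S$ such that $\overline W(F)$ has distinct eigenvalues and $\xi\beta(F)=-1$. For these, $F-1$ is invertible on $M$. By \textsc{IRR} and the choice of $K$, there is such an $F$ with $\eps(F)=1$. Put
\[
\Psi(F)=\big\langle H_F,\ z(F)+c(F)\wedge F(F-1)^{-1}d(F)\big\rangle .
\]

Let $G'$ be the kernel of the action on $W$, $\xi\beta$ and $\mu_{p^\infty}$. The quotient $G_S/G'$ has reductive Lie algebra, with no invariants in $M$ or $M(1)$. So $c$ and $d$ restrict to non-zero equivariant homomorphisms on $G'$. Since $M$ and $M(1)$ are irreducible and non-isomorphic, the pairs $(c(g),d(g))$ with $g\in G'$ span $M\oplus M(1)$ over $E$.

Replace $F$ by $[g,g']F$, with $g,g'\in G'$. This leaves $H_F$, $c(F)$ and $d(F)$ unchanged. It changes $z(F)$ by
\[
\pm\big(c(g)\wedge d(g')-c(g')\wedge d(g)\big).
\]
These elements span $\g$ over $E$, so we may assume $\Psi(F)\ne0$. By Chebotarev's theorem we can choose $q$ with $\Frob_q$ so close to $F$ that (a) holds and $|\Psi(\Frob_q)|=|\Psi(F)|$.

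\emph{Reciprocity.} Write $\widetilde W=(1+w)W$, in a basis in which the form and the flag are constant. Then $w$ is a cocycle with values in $\g\otimes E/\OO$. Write the lifted cocycle as $ac+c'$, with $c'(G_p)\subset M^{\ge0}\otimes E/\OO$. We have $\partial c'=-a\,w\cup c$, so
\[
\omega=c'\cup d-a\,w\cup z
\]
is a $2$-cocycle with values in $(E/\OO)(1)$. The sum of its local invariants is zero.

At each finite $v\in S$, the invariant is $-a\langle w,z_v\rangle$. At $p$ we use here that $M^{\ge0}$ and $M^{>0}$ are orthogonal. The functional $\langle\,\cdot\,,z_v\rangle$ vanishes on the divisible part of the local condition, which has finite index independent of $q$. So these invariants are killed by a fixed power of $p$.

At $q$ we have $d=\partial m_q$ with $m_q=(\Frob_q-1)^{-1}d(\Frob_q)$. The invariant is the pairing of $-aw$ with the unramified cocycle $z+c\cup m_q$. This equals $\pm a\lambda\Psi(\Frob_q)$, and (b) follows.
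\end{proof}

\subsection{The inductive step}
Fix $m$, and take $q$ and $\overline\alpha$ from Lemma \ref{primes}. Call a quantity \emph{bounded} if it is non-zero and its $p$-adic valuation is bounded above independently of $m$.

\subsubsection*{Level structure at $q$}
In each genus, let $Q\subset\Sp_{2g}(\Z_q)$ be the Klingen parahoric subgroup. Let $\Delta$ be the quotient of order $p^m$ of its factor $\mathbb F_q^\times$, and let $Q_1$ be the kernel of $Q\to\Delta$. Let $1+t$ be a generator of $\Delta$.

Let $e_\alpha$ project onto the part where the normalized Klingen operator $U_q$ has residual eigenvalue $\overline\alpha$ in genus $n-1$, and $\beta'(q)\overline\alpha$ in genus $n$. In both cases this is a simple residual eigenvalue of Frobenius. Since $q\equiv1$ modulo $p$, we have the two usual consequences.
\begin{itemize}
\item A local representation contributing to the image of $e_\alpha$ is irreducibly induced from a character $\mu$ and a spherical representation of $\Sp_{2g-2}$. Its parameter is the sum of $\mu\oplus\mu^{-1}$ and an unramified one, and $\mu$ gives the action of $\Delta$.
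\item On forms of level prime to $q$, the operator $\mathrm{Tr}\circ e_\alpha$ is a unit of the Hecke algebra, where $\mathrm{Tr}$ is the trace from level $Q$ to level $\Sp_{2g}(\Z_q)$. Residually it counts the Frobenius eigenvalues equal to the chosen one.
\end{itemize}

Form $\Xi$ with $S\cup\{q\}$, $h\otimes1_{Q_1}$ and $h'\otimes1_{Q_1}$, keeping the same group $Z$. Apply $e_\alpha$ in both genera, and call the result $\Xi_q$.

\subsubsection*{Hecke algebras}
Let $\bT$ be the Hecke algebra over $\OO[\Delta]$ of the classical ordinary cusp forms of genus $n-1$ at this level, with the weight, nebentypus and residual data of $\sigma$, in the image of $e_\alpha$. It is reduced. It acts on the genus $n-1$ factor of $\Xi_q$, which is classical by construction and cuspidal as in Lemma \ref{dense}. Let $\p$ be the kernel of $\sigma:\bT\to\OO$. By \textsc{IRR}, $W$ deforms to an ordinary orthogonal representation over $\bT$.

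Let $\bT'$ be the analogous quotient of $\TT_n$ at the weight of $y$. Let $\bR\subset\bT'\times\bT$ be the $\OO[\Delta]$-algebra generated by the pairs of traces, where on $\bT$ we use $W\beta'\oplus\xi\beta'\oplus\xi$. Let $\mathfrak J$ be the kernel of $\bR\otimes_{\OO[\Delta]}\bT\to\bT$.

A tame generator at $q$ acts by $(1+t)^{\pm1}$ on two eigenlines of Frobenius, and trivially on their complement. So the pseudocharacter over $\bR/t$ is unramified at $q$, and $\bR/t$ is a quotient of $R_{\beta'}\otimes_{\Lambda_n}\OO$. The latter ring does not depend on $q$, and its cotangent module at $y$ is finite by Proposition \ref{onebranch}.

\subsubsection*{Four elements}
We construct the following elements. The values of $e_1$, $e_2$ and $e_3$ at $(y,\sigma)$ or $\sigma$ will be bounded.
\begin{enumerate}
\item \emph{An element $e_1\in\bR\otimes\bT$ with $e_1\mathfrak J=0$.} The fibre of $\mathfrak J$ at $(y,\sigma)$ is the cotangent module of $\bR/t$ at $y$. Take $e_1$ in the Fitting ideal of $\mathfrak J$.

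\item \emph{An element $e_2\in\bT$ with $e_2\p\subset t\bT$.} The fibre of $\p/t\bT$ at $\sigma$ is a quotient of the same cotangent module. Use its Fitting ideal.

\item \emph{An element $e_3\in\bT$ vanishing at all inadmissible points.} Consider the Selmer modules over $\bT$ of the four groups in the definition of admissibility. At $q$, require the classes to be unramified on the summand where $G_q$ acts trivially. This condition is automatic in characteristic zero. At $\sigma$ it forces classes with torsion coefficients to be unramified at $q$. So the fibres at $\sigma$ are finite and independent of $q$. Take a product of elements of the four Fitting ideals.

If $\xi=1$, multiply also by a trace $\tr(g(\iota-1)^{2n-2})$ that is non-zero at $\sigma$. Here $\iota$ is a power of the inertia element given by \textsc{ST}, chosen to act unipotently in every characteristic zero lift of $\overline W$.

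\item \emph{An element $D\in p^{C_1}t+\p^2$, with $C_1$ independent of $m$, vanishing at all points of defect at least $r$.} Let $\mathcal X$ be the Selmer module of $H^1_{\ge0}(W\xi\beta)$ over $\bT$, and let $\mathfrak f=\mathrm{Fitt}_{r-1}(\mathcal X)\subset\p$. This ideal vanishes at the required points.

Since $\Frob_q-1$ is invertible on $M$, the fibre of $\mathcal X$ at $\sigma$ is independent of $q$. It has rank $r$. Take a presentation of $\mathcal X$ with $j$ generators. Some minor of size $j-r$ has a bounded value $a$ at $\sigma$, and all larger minors lie in $\mathfrak f$. By Cramer's rule, $ac$ lifts to a Selmer class over
\[
\bT/(\p^2+\mathfrak f)=\OO\oplus\p/(\p^2+\mathfrak f).
\]
Push forward along any homomorphism $\p/(\p^2+\mathfrak f)\to E/\OO$, and apply Lemma \ref{primes}(b) with $\lambda$ the image of $t$. We get $p^{C_0}at\in\p^2+\mathfrak f$. This gives $D\in\mathfrak f$.
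\end{enumerate}

\subsubsection*{The congruence}
We claim that $e_1e_3D\,\Xi_q$ vanishes after projecting both factors to any one character of $\Delta$. Decompose the projection into components indexed by pairs of eigensystems $(y',\sigma')$.
\begin{itemize}
\item If $y'\ne y_{\beta'}(\sigma')$, the component is killed by $e_1$.
\item If $\sigma'$ is inadmissible or has defect at least $r$, it is killed by $e_3D$, since $\bT$ is reduced.
\item Otherwise it is zero by $(\mathrm F_{\sigma'})$, which holds by induction.
\end{itemize}

A Fourier coefficient $\mathsf a$ defines an $\OO[\Delta]$-linear functional $f\mapsto\sum_{\delta\in\Delta}\mathsf a(\delta^{-1}f)\,\delta$. Let $\mathbf a$ be the product of such functionals in the two genera. We have $e_2^2D=t(p^{C_1}e_2^2+te_4)$ for some $e_4\in\bT$. The claim therefore gives
\[
t\cdot\mathbf a\big(e_1e_3(p^{C_1}e_2^2+te_4)\,\Xi_q\big)=0 .
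\]
The annihilator of $t$ in $\OO[\Delta]$ is generated by $\sum\delta$, whose augmentation is $p^m$. Taking the augmentation of $\mathbf a$ replaces $1_{Q_1}$ by $1_Q$. If $\Xi_Q$ denotes the resulting measure, we obtain
\[
p^{C_1}e_1e_2^2e_3\,\Xi_Q\equiv0\pmod{p^m}.
\]

At level $Q$ we have $t=0$. So $e_1e_2$ kills the ideal of $(y,\sigma)$, and acts as a bounded multiple of the projector onto that component. Now take traces to level prime to $q$ in all variables, and use Proposition \ref{kernel}(b). For a constant $C_2$ independent of $m$, we get
\[
p^{C_2}\,P_q(\nu)P_q(\nu')\,\Xi^{(y,\sigma)}\equiv0\pmod{p^m},\qquad P_q(\nu)=\det\big(1-\nu(\Frob_q)\,y(\Frob_q)\big).
\]
This is a congruence of measures on $Z\times Z$.

On each branch, $P_q$ is a polynomial with constant term $1$ in a group element of infinite order. So it is non-zero modulo the uniformizer of $\OO$, and it can be cancelled from the congruence. Letting $m$ tend to infinity gives $\Xi^{(y,\sigma)}=0$.

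This proves \eqref{F} and completes the induction. Theorem \ref{main} follows from Lemma \ref{pointwise}. \qed

\section{Theorem \ref{torsion}}\label{sec-torsion}

By semicontinuity, it suffices to treat one specialization $W$. We use a crystalline one whose Hodge--Tate weights differ by at least $2$. Our Selmer groups are then contained in the Bloch--Kato groups $H^1_f$.

We apply the main theorem of Thorne \cite{Th} in the following form. Let $\varrho$ come from a regular algebraic, essentially self-dual, cuspidal representation over a totally real field $F$. Let $\mathfrak h\subset\mathfrak{gl}(\varrho)$ be the Lie algebra preserving its form. Let $K'$ be an imaginary quadratic field such that $\varrho$ is irreducible over $FK'(\mu_{p^\infty})$. Then
\[
H^1_f(F,\mathfrak h)=0,\qquad H^1_f\big(F,(\mathfrak{gl}(\varrho)/\mathfrak h)\otimes\eps_{K'}\big)=0 .
\]

Suppose that $W$ is a summand of $\mathfrak h$ when $n$ is even, and of $\mathfrak{gl}(\varrho)/\mathfrak h$ when $n$ is odd. Then $H^1_f(\Q,W\xi')=0$ for every $\xi'$ in \textsc{TOR}. Indeed, if $\xi'$ is even we enlarge $F$ to split it, and if $\xi'$ is odd we take $\eps_{K'}=\xi'$.

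In case (b), symmetric powers of $f$ are automorphic by \cite{NT}. The representation $\varrho=\Sym^{n-1}\rho_f$ has the property just described. The choice $\varrho=W$ handles $\wedge^2W$.

In case (a), choose a regular point at which the sums $\pm\lambda_1\pm\dots\pm\lambda_{n-1}$ are distinct and far apart. Lift $W$ to a geometric representation with values in $\mathrm{GSpin}_{2n-1}$ \cite{Pat}, and let $\varrho$ be its spin representation. It has dimension $2^{n-1}$, and it is ordinary, potentially crystalline and regular. Its residual image contains the perfect group $\mathrm{Spin}_{2n-1}(\mathbb F_p)$, which acts irreducibly.

Put $j=\lfloor n/2\rfloor$. Complex conjugation has the eigenvalue $-1$ with multiplicity $2j$ on $W$, so its lift has similitude $(-1)^j$. This is also the sign of the invariant form on the spin representation. Thus $\varrho$ is odd.

By \cite[Theorem 4.5.1]{BLGGT}, $\varrho$ is automorphic over a totally real field $F$ that does not shrink its residual image. Finally,
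\[
\mathfrak{gl}(\varrho)=\bigoplus_{i=0}^{n-1}\wedge^{2i}W,
\]
and $\mathfrak h$ is the sum of the terms with $i$ odd. The term $i=1$ is $\wedge^2W$, and the term $i=n-1$ is $W$. \qed

\appendix

\section{Three compatibilities}

\begin{lemma}\label{fe}
Let $\rho$ be $V$, $W$ or $\xi$, and let $j$ be the dimension of $\rho^+$ for the sign $+$. The relation
\[
\LL^-_\rho(\nu)\ \propto\ \nu_p(-1)^j\prod_{\ell\mid N}\gamma_\ell(\rho\otimes\nu)\cdot\LL^+_\rho(\nu^{-1}\eps)
\]
transforms a $p$-adic $L$-function of either sign into one of the other sign. The two signs in Theorem \ref{main} are equivalent.
\end{lemma}

\begin{proof}
At $\ell\mid N$, the semisimplification of $\rho$ is a sum of representations with finite image, twisted by unramified characters with unit values. This defines $\gamma_\ell(\rho\otimes\nu)$. On each branch it is a monomial in $\nu(\Frob_\ell)$ times a quotient of two polynomials with constant term $1$. It is multiplicative in $\rho$ and commutes with specialization, including $\pi$.

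At classical points, the relation is the complex functional equation. At $p$ we use that $(\rho/\rho^+)^\vee$ is the subspace attached to the opposite sign, and that $\gamma(s,\mu)\gamma(1-s,\mu^{-1})=\mu(-1)$.

The values of $j$ are $n$, $n-1$ and $1$. So the factor for $V$ specializes to the product of the factors for $W$ and $\xi$.
\end{proof}

\begin{lemma}\label{across}
Suppose that $\LL_0$ and $\LL_1$ are $p$-adic $L$-functions for $(V,V^+)$ on the same parity, for $s=0$ and $s=1$ respectively. Then $\LL_0\propto\LL_1$.
\end{lemma}

\begin{proof}
It suffices to treat a general regular point, where $V$ is cuspidal on $\GL_{2n}$. Choose integers $u_i$ with
\[
\lambda_1>u_1>\lambda_2>\dots>u_{n-1}>\lambda_n .
\]
Let $\Sigma_0$ be the isobaric sum of unitary cuspidal representations attached to ordinary CM forms of weights $2u_i+1$. For an even character $\eta$ of $Z$ of finite order, put $\Sigma_\eta=\eta\boxplus\Sigma_0$. This is a cohomological, nearly ordinary representation of $\GL_{2n-1}$. The weights of $V$ and $\Sigma_\eta$ interlace, and $s=0,1$ are critical for $V\times\Sigma_\eta$.

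We use the $p$-adic Rankin--Selberg modular symbol of Liu and Sun \cite{LS}; the case of two cuspidal factors is due to Januszewski \cite{Ja}. The symbol needs compact support only on $\GL_{2n}$, and $\Sigma_\eta$ contributes through its Eisenstein cohomology class \cite{Ma,GH}. On a fixed branch it gives one bounded measure $\mu_\eta$ such that, for both $s=0$ and $s=1$,
\[
\mu_\eta(\chi\eps^s)=c_\eta\,c_\infty(s)\,\gamma\big(s,(V\otimes\Sigma_\eta)^+\otimes\chi\big)^{-1}L^S(s,V\times\Sigma_\eta\otimes\chi).
\]
The constant $c_\eta$ is independent of $s$ and $\chi$. The constant $c_\infty(s)\ne0$ is archimedean, so it is independent of $\eta$.

The $L$-values are non-zero for almost all $\chi$. In the quotient $\mu_\eta/\mu_1$, both $c_\infty(s)$ and the factors involving $\Sigma_0$ cancel. Hence, on the chosen branch,
\[
\frac{\LL_0(\nu\eta)}{\LL_0(\nu)}=\frac{c_1\,\mu_\eta(\nu)}{c_\eta\,\mu_1(\nu)}=\frac{\LL_1(\nu\eta)}{\LL_1(\nu)} .
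\]
So $\LL_0/\LL_1$ takes one and the same value at infinitely many points of every branch of its parity. It is a quotient of bounded measures, so it is constant.
\end{proof}

The last lemma is Theorem \ref{gross}. We repeat Gross's argument because we need it for arbitrary tame conductor and in the normalization \eqref{INT}.

\begin{lemma}\label{grosslemma}
For $\xi\nu$ odd, $\LL_K(\nu)|_{X=0}\propto L_p(\xi\nu)\,L_p(\xi\beta\nu)$.
\end{lemma}

\begin{proof}
It suffices to take $\nu=\chi$ of finite order and ramified at $p$. Put $\theta=\xi\beta\chi$, which is even and non-trivial.

The limit formulas of Kronecker and Katz \cite[II.5]{dS} give a linear combination $u$ of elliptic units with
\[
\log|u|=(L^S)'(0,\theta|_{G_K}),\qquad \LL_K(\chi)|_{X=0}=c\,\gamma(0,\theta)^{-1}\log_pu .
\]
The formulas of Dirichlet and Leopoldt give a linear combination $u'$ of circular units with
\[
\log|u'|=(L^S)'(0,\theta),\qquad L_p(\theta)=c'\,\gamma(0,\theta)^{-1}\log_pu' .
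\]
Here $c$ and $c'$ are independent of $\chi$.

Both $u$ and $u'$ lie in the same eigenspace for $G_K$ in the units, and this eigenspace is a line by Dirichlet's unit theorem. The complex factorization gives $u=L^S(0,\xi\chi)\,u'$. Apply $\log_p$ to conclude.
\end{proof}

\end{document}
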